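\documentclass[10pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
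\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Blow-up for the Beris--Edwards system]{Finite-time blow-up for the three-dimensional Beris--Edwards system in a convex polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that strong solutions of the three-dimensional Beris--Edwards system can become singular in finite time. There is no external force, the coefficients are constant, the free energy is the one-constant Landau--de Gennes energy, and the alignment parameter $\xi$ is any nonzero number. The domain is a thin convex pyramid, the velocity satisfies the no-slip condition, and the Q-tensor equals a constant on the boundary. This constant and the viscosity are large. The singularity forms at the apex and is asymptotically self-similar, with $\|\nabla u(t)\|_{L^2}$ growing like $(T-t)^{-1/4}$. Every weak solution with the same data develops it. The singularity is carried by an elastic pulse, close to a Korteweg--de Vries soliton, which travels down the pyramid and is compressed by the walls.
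\end{abstract}
\maketitle

\section{Introduction}
A nematic liquid crystal flows like a fluid, but its molecules have a preferred local orientation. The Landau--de Gennes theory records this orientation in a symmetric trace-free $3\times3$ matrix $Q$, with free energy
\[
\int_\Omega \frac L2|\nabla Q|^2+\cF_B(Q)\,dx,\qquad \cF_B(Q)=\frac a2\tr Q^2-\frac b3\tr Q^3+\frac c4(\tr Q^2)^2,
\]
where $L,c>0$ and $a,b\in\R$. The Beris--Edwards system \cite{BE} couples $Q$ to an incompressible velocity $u$:
\begin{equation}\label{BE}
\begin{aligned}
\partial_tu+(u\cdot\nabla)u+\nabla p&=\mu\Delta u+\Div\sigma(Q,\mathcal H)-\mathcal H\nabla Q,\qquad \Div u=0,\\
\partial_tQ+(u\cdot\nabla)Q-S(u,Q)&=M\mathcal H,\qquad \mathcal H=L\Delta Q-\cF_B'(Q).
\end{aligned}
\end{equation}
Here $\mu,M>0$, $(\mathcal H\nabla Q)_k=\mathcal H:\partial_kQ$, and $\cF_B'$ is the gradient of $\cF_B$ among symmetric trace-free matrices. With $D$ and $W$ the symmetric and skew parts of $\nabla u=(\partial_ju_i)$,
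\begin{align*}
S(u,Q)&=WQ-QW+\xi(QD+DQ)+\tfrac{2\xi}3D-2\xi(D:Q)(Q+\tfrac13I),\\
\sigma(Q,\mathcal H)&=Q\mathcal H-\mathcal HQ-\xi(\mathcal HQ+Q\mathcal H)-\tfrac{2\xi}3\mathcal H+2\xi(Q:\mathcal H)Q.
\end{align*}
The parameter $\xi$ measures how strongly the flow aligns the molecules. We impose
\begin{equation}\label{BC}
u=0,\quad Q=Q_b:=sN\quad\text{on }\partial\Omega,\qquad N=e_3\otimes e_3-\tfrac13I,
\end{equation}
with a constant $s>0$.

Benavides and Weber \cite{BW} recently proved that a fully discrete finite element method for \eqref{BE} on polytopal domains converges along subsequences to a weak solution, using no regularity beyond the energy inequality. This raises the question whether solutions that start out strong can really lose their regularity in such a domain. Our goal is to show that they can. Let $\xi\ne0$ and the ratio $\varrho=\mu/(ML)>0$ be arbitrary, and let $\Omega$ be a sufficiently thin pyramid over a regular polygon with sufficiently many sides. Theorem \ref{main} states that whenever $\mu/\sqrt L$ is large enough, there are a constant $s$ and a strong solution of \eqref{BE}--\eqref{BC} on an interval $[0,T)$ such that
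\[
(T-t)^{1/4}\|\nabla u(t)\|_{L^2}\quad\text{and}\quad (T-t)^{1/4}\|\nabla^2Q(t)\|_{L^2}
\]
have finite nonzero limits as $t\to T$. The bulk coefficients are arbitrary, and they can be chosen so that $Q_b$ minimizes $\cF_B$. The singularity sits at the apex, and $s$ is large. We make no claim for smooth domains, for $Q_b=0$, or for tensors with eigenvalues in $[-\frac13,\frac23]$.

Global weak solutions of \eqref{BE} were constructed in \cite{PZ11,PZ12,ADL14,ZSX}. Strong solutions are known to exist for short times or small data \cite{ADL16,HHW}. In two dimensions without boundary, global regularity and uniqueness were shown in \cite{PZ11,PZ12,CRWX,DZ}. In three dimensions there is partial regularity for $\xi=0$ \cite{DHW} and weak--strong uniqueness in $\R^3$ \cite{YZ}. Singularities are known for the simplified Ericksen--Leslie system \cite{HLLW}, where they come from the unit-length constraint, and for a Q-tensor gradient flow whose energy is unbounded below \cite{IXZ}. Neither cause is present in \eqref{BE}. For the Navier--Stokes equations, blow-up with a smooth force was obtained in 2026 \cite{OAI,LR}, and an unforced, discretely self-similar example has been announced by Alp\"oge and Buckmaster (see \cite[Section 1.4]{Gev}). Such flows solve \eqref{BE} with $Q\equiv0$ when $\xi=0$, but not when $\xi\neq0$. To our knowledge, no singularity was previously known for \eqref{BE} with $\xi\ne0$. Ours is driven by the coupling, and the convective terms are only a perturbation. Its profile is a backward self-similar solution of Leray's type, which for the Navier--Stokes equations in $\R^3$ is excluded by \cite{NRS,Tsai}.

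The mechanism is as follows. When $|Q|$ is large, the terms of highest degree in $S$ and $\sigma$ support fast, weakly damped elastic waves. A thin cone guides these waves toward its tip, and long waves obey a Korteweg--de Vries (KdV) equation with slowly varying coefficients. A KdV soliton narrows as its amplitude grows, so it can follow the shrinking cross-section all the way to the tip. We find an exact balance between this focusing and the viscous damping. Solitary waves in narrowing channels are classical \cite{Miles}, and related mechanisms underlie the collapsing rings of \cite{MRS} and the self-similar KdV profiles of Koch \cite{Koch}. Corners were used to produce Euler singularities in \cite{EJ}. Our passage from the reduced equation to the full one follows the general strategy of Friesecke and Pego \cite{FP}.

There are three main difficulties. First, in a cone of opening $\theta$ the pulse has amplitude $\theta^{2/3}$ while the damping is of order $\theta$, so dissipation does not control the quasilinear terms. We recover the missing derivative from analyticity in time. Second, the linearized problem is compact only because of dispersion, which calls for a local elliptic estimate that is uniform in $\theta$. Third, the self-similar solution has infinite energy and unknown unstable modes. We transfer it to a bounded domain with a Mellin transform in time.

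Section \ref{sec:prelim} fixes notation and the notions of solution. Section \ref{sec:cone} constructs the self-similar solution, and Section \ref{sec:bounded} proves the blow-up theorem. The appendices treat the reduced equation and weak--strong uniqueness.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Rescaling $u$ and $t$ reduces \eqref{BE} to the case $L=1$, with $\mu$ and $M$ replaced by $\mu/\sqrt L$ and $M\sqrt L$ and $\cF_B$ by $\cF_B/L$. We therefore assume $L=1$ and $\mu=\varrho M$. Unlabelled norms and inner products are those of $L^2$, and a dot denotes $\partial_t$. For a bounded convex set $\omega\subset\R^2$ containing $0$ and $\theta>0$, let
\[
K=\{x: x_3>0,\ (x_1,x_2)\in\theta x_3\omega\},\qquad K_R=K\cap\{x_3<R\}.
\]
Let $\cO$ be $K$ or a bounded convex domain. For $U=(P,u)$, with $P$ scalar or tensor valued, put
\[
Z=Z_U=(\nabla P,u),\qquad \|U\|_E=\|Z\|,\qquad \|U\|_D^2=\|\Delta P\|^2+\varrho\|\nabla u\|^2 .
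\]
The space $\cV$ consists of the pairs that vanish on $\partial\cO$, satisfy $\Div u=0$, and have $\|U\|_\cV=\|U\|_E+\|U\|_D<\infty$. By convexity, $\|\nabla^2P\|\le\|\Delta P\|$ on $\cV$ \cite[Chapter 3]{Gri}. We identify pairs with functionals on $\cV$ through the inner product of $\|\cdot\|_E$, and we set $\langle J(h,F),\tilde U\rangle=-(h,\Delta\tilde P)-(F,\nabla\tilde u)$. With $Q=Q_b+P$, the problem \eqref{BE}--\eqref{BC} becomes
\begin{equation}\label{abs}
\dot U+\cA(Q)U+J\cC(U,U)=J\cB(Q),
\end{equation}
where
\begin{gather*}
\cA(Q)U=-J\big(M\Delta P+S(u,Q),\ \mu\nabla u+\sigma(Q,\Delta P)\big),\\
\cC(U,U)=\big(u\cdot\nabla P,\ u\otimes u+(\partial_iP:\partial_jP)_{ij}\big),\qquad \cB(Q)=-\big(M\cF_B'(Q),\ \sigma(Q,\cF_B'(Q))\big).
\end{gather*}
The pointwise identity $S(u,Q):\mathcal H=-\sigma(Q,\mathcal H):\nabla u$ (see \cite{BW}) and an integration by parts give, for every bounded coefficient $Q$,
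\begin{equation}\label{coer}
\langle\cA(Q)U,U\rangle=M\|U\|_D^2,\qquad \langle J\cC(U,U),U\rangle=0 .
\end{equation}

Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let $\chi_R=\chi(x_3/R)$. Since $u$ has zero flux through the sections of $K$, Bogovski\u\i's operator \cite[Section III.3]{Gal} gives $\mathsf b\in H^1_0(K_{2R}\setminus K_R)$ with $\Div\mathsf b=\nabla\chi_R\cdot u$ and $\|\mathsf b\|+R\|\nabla\mathsf b\|\lesssim\|u\|_{L^2(K_{2R}\setminus K_R)}$. We write $C_RU=(\chi_RP,\chi_Ru-\mathsf b)$. On the shell $K_{2R}\setminus K_R$, the boundary conditions give $\|P\|\lesssim R\|\nabla P\|$ and $\|Z\|\lesssim R\|\nabla Z\|$.

\subsection{Weak and strong solutions}
Let $\Omega$ be bounded and convex. The following notion of weak solution is that of \cite[Definition 2.1]{BW}, adapted to \eqref{BC}. The requirement $\mathcal H\in L^2$ made there is equivalent to $P\in L^2(0,T;H^2)$ here.

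\begin{definition}
A weak solution on $[0,T]$ is a distributional solution $U\in L^2(0,T;\cV)$ with $\|U\|_E$ essentially bounded, which attains its initial value in $\|\cdot\|_E$ and satisfies, for almost every $t$,
\[
\tfrac12\|U(t)\|_E^2+\int_\Omega\cF_B(Q(t))+\int_0^t\mu\|\nabla u\|^2+M\|\mathcal H\|^2\le\tfrac12\|U(0)\|_E^2+\int_\Omega\cF_B(Q(0)).
\]
A strong solution on $[0,T)$ is a solution of \eqref{abs} that lies in $H^1(0,T';\cV)$ for every $T'<T$.
\end{definition}

A strong solution satisfies the energy equality, and $(u,Q)$ is continuous on $[0,T)$ with values in $H^1\times H^2$.

\begin{lemma}\label{ws}
A weak and a strong solution with the same initial value agree as long as both exist.
\end{lemma}
The proof is in Appendix \ref{app:ws}.

\section{Self-similar solutions in a thin cone}\label{sec:cone}
In this section $\cO=K$ and $\cB=0$. Unless stated otherwise, implicit constants do not depend on $\theta$, and limits are taken as $\theta\to0$.

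\subsection{The scalar model}
Let $k_0=2|\xi|\sqrt{2/3}$. Write $Q=s\widehat Q$ and $u=\operatorname{sgn}(\xi)\sqrt{2/3}\,s\,v$, use $k_0s^2t$ as the new time, and put $\eps=M/(k_0s^2)$. Then \eqref{BE} without the bulk terms reads
\begin{equation}\label{scaled}
\partial_t\widehat Q+(\nabla v:\widehat Q)\widehat Q-\eps\Delta\widehat Q=s^{-1}h_0,\qquad
\partial_tv+\nabla p-\tfrac32\Div\big((\widehat Q:\Delta\widehat Q)\widehat Q\big)-\varrho\eps\Delta v=s^{-1}\Div F_0 .
\end{equation}
Here $h_0$ and $F_0$ are sums of terms that are linear in $(\nabla v,\Delta\widehat Q)$ or quadratic in $(v,\nabla\widehat Q)$, with coefficients polynomial in $\widehat Q$ and $s^{-1}$. For $s=\infty$, the ansatz $\widehat Q=\rho N$ gives the scalar model
\begin{equation}\label{scalar}
\partial_t\rho+\rho^2\partial_3v_3=\eps\Delta\rho,\qquad \partial_tv+\nabla p=e_3\partial_3(\rho^2\Delta\rho)+\varrho\eps\Delta v,\qquad \Div v=0,
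\end{equation}
with $\rho=1$ and $v=0$ on $\partial K$. We set
\[
\theta=\delta^3,\qquad \eps=\nu\theta,\qquad \rho=1+\delta^2q,\qquad v=\delta^2u,
\]
and treat $\nu>0$ as an unknown. Until the end of this section, $u$ denotes this rescaled velocity.

We seek $U=(q,u)$ of the self-similar form $U(x,t)=(q(x/\ell),\ell^{-1}u(x/\ell))$, where $\ell=\sqrt{1-2\theta t}$. We identify $U$ with its value at $t=0$ and write $U_n=\partial_t^nU|_{t=0}$. Then
\begin{equation}\label{hom}
\|U_n(t)\|_E=\ell^{1/2-2n}\|U_n\|_E,\qquad \|U_n(t)\|_D=\ell^{-1/2-2n}\|U_n\|_D .
\end{equation}
Introduce coordinates $(y,z)\in\omega\times\R$ by $x=(wy,w/\theta)$ with $w=e^{\theta z}$, and let $\zeta=\delta z$. Then $dx=w^3dy\,dz$ and $w\nabla=(\nabla_y,\partial_z-\theta y\cdot\nabla_y)$, and
\begin{equation}\label{shift}
q_{n+1}=(\partial_z+2n\theta)q_n,\qquad u_{n+1}=(\partial_z+(2n+1)\theta)u_n .
\end{equation}

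\subsection{The cross-section and the reduced equation}
Let $\omega$ be a disk or a regular $\mathsf n$-gon centered at $0$, with $\mathsf n$ large. All fields are taken equivariant under the rotation by $2\pi/\mathsf n$ about the $x_3$-axis. This class is preserved by \eqref{BE}. Let $H_\omega$ be the space of invariant functions in $H^1_0(\omega)$ with zero mean. We dilate $\omega$ so that the minimum of $\|\nabla\eta\|^2/\|\eta\|^2$ over $H_\omega$ is $1$. A minimizer $\varphi\in H^2(\omega)$ with $\|\varphi\|=1$ satisfies $-\Delta\varphi=\Phi:=\varphi-b_*$ for a constant $b_*$. Let $\cT$ be the inverse of the Neumann operator $-\Delta$ on invariant functions of zero mean, and set
\[
\alpha=(\cT\varphi,\varphi)-1,\qquad \kappa=6\int_\omega\varphi|\nabla\varphi|^2=3\int_\omega\varphi^2\Phi,\qquad d_*=\|\Phi\|^2+\varrho=1+b_*^2|\omega|+\varrho .
\]
For $0<d\le1$ and $f$ of zero mean, let $\bv_df$ minimize $\|\bv\|^2+d^2\|\nabla\bv\|^2$ among $\bv\in H^1_0(\omega;\R^2)$ with $\Div\bv=f$. The Lagrange multiplier defines a symmetric operator $\cT_d$, with
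\begin{equation}\label{Td}
(\bv_df,g)+d^2(\nabla\bv_df,\nabla g)=(\cT_df,\Div g)\quad(g\in H^1_0),\qquad \|\bv_df\|+d\|\nabla\bv_df\|\lesssim\|f\| .
\end{equation}

\begin{lemma}\label{cross}
If $\mathsf n$ is large, the following hold.
\begin{enumerate}[\rm(a)]
\item The minimizer $\varphi$ is unique up to sign, $\alpha>0$, and $\kappa\neq0$.
\item As $d\to0$, $\cT_d\to\cT$ in operator norm on $L^2$, and $d\|\nabla\bv_df\|\to0$ for each $f$.
\item For small $d$ and all real $k\ne0$, the form
\[
\mathfrak a_k(q,\eta)=(\nabla q,\nabla\eta)-(q,\eta)+k^2\big((I-\cT_d)q,\eta\big)
\]
on $H_\omega$, normed by $\|\eta\|_k^2=\|\nabla\eta\|^2+k^2\|\eta\|^2$, has inf-sup constant $\gtrsim\min(k^2,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu_1\le\mu_2$ be the first two positive Neumann eigenvalues in the invariant class. Consider the disk first. For large $\mathsf n$, the low eigenfunctions are radial. The radius is the Bessel zero $j_{2,1}\in(5.13,5.14)$, and up to normalization $\varphi=J_0(|y|)-J_0(j_{2,1})$ and $\Phi=J_0(|y|)$. Since $j_{1,1}<j_{2,1}<j_{1,2}$, we have $\mu_1<1<\mu_2$. We use the classical values $-0.14<J_0(j_{2,1})<-0.13$ and $J_0\ge-0.41$. Where $J_0<0$ they give $|\varphi|\le0.28$. Also $J_0(r)\ge1-r^2/4$ on $[0,2]$. Hence
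\[
\int_0^{j_{2,1}}\varphi^2\Phi\,r\,dr\ge\int_0^2(1-r^2/4)^3r\,dr-0.41\cdot0.28^2\cdot\tfrac12\,5.14^2>0.5-0.43>0 .
\]
The regular $\mathsf n$-gons are equivariant bi-Lipschitz images of the disk, by maps whose differentials tend to $I$ uniformly. So $\mu_1,\mu_2,b_*$ and $\kappa=3\int\varphi^3-3b_*$ converge to their values for the disk. Thus $\mu_1<1<\mu_2$ and $\kappa\ne0$ in all cases.

Let $H'$ be the subspace of $H_\omega$ orthogonal to the first nonconstant Neumann eigenfunction. It has codimension at most one, and on it $\|\nabla\eta\|^2\ge\mu_2\|\eta\|^2$ and $(\cT\eta,\eta)\le\|\eta\|^2/\mu_2$. So $H'$ contains no minimizer, and $\varphi$ is unique up to sign. The inequality $1=\|\varphi\|^4\le\|\nabla\varphi\|^2(\cT\varphi,\varphi)$ is strict because $1$ is not a Neumann eigenvalue. This proves (a).

The minimum $(\cT_df,f)$ decreases as $d\to0$ to $(\cT f,f)$, which is the least value of $\|\bv\|^2$ among fields with divergence $f$ and zero normal trace. This gives strong convergence and $d\|\nabla\bv_df\|\to0$. Bogovski\u\i's operator, which is compact on $L^2$, bounds $\cT_d$ above by a fixed compact operator plus $O(d^2)$. So the convergence holds in norm, which is (b).

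For small $d$ we now have $\mathfrak a_k(\eta,\eta)\gtrsim\|\eta\|_k^2$ on $H'$ and $\mathfrak a_k(\varphi,\varphi)\le-\alpha k^2/2$. The min-max principle gives (c).
\end{proof}

Let $\cW_r$ be the Banach algebra of functions $A(\zeta)$ with $\int e^{r|k|}|\hat A(k)|\,dk<\infty$. For $F\in\cW_r$, let $A=R_\nu F$ be the solution in $\cW_r$ of
\begin{equation}\label{red}
4\zeta A'+(1+\nu d_*)A-\alpha A'''=F' .
\end{equation}
Appendix \ref{app:ode} shows that $R_\nu$ is well defined and proves the next lemma.

\begin{lemma}\label{ode}
There are $\nu_*,r_0>0$, a Schwartz function $a_*$, and a real function $A_*\ne0$ such that
\[
A_*=\kappa R_{\nu_*}(A_*^2),\qquad |\hat A_*(k)|\lesssim|k|^{-3/4}e^{-r_0|k|}.
\]
For $0<r<r_0$, the operator on $\cW_r\times\C$ given by
\[
\mathsf T_0(A,\nu')=\big(2\kappa R_{\nu_*}(A_*A)+\kappa\nu'\partial_\nu R_{\nu_*}(A_*^2),\ \nu'-(A,a_*)\big)
\]
has compact square, and $I-\mathsf T_0$ is invertible.
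\end{lemma}

\subsection{Function spaces}
Fix $r=r_0/4$ and write $\cW=\cW_{r/2}$. With $\gamma_n=r^n\delta^{-n}/n!$ and $c_n=n\delta^{1/2}\gamma_n$, define
\begin{gather*}
\|U\|_*=\sum_{n\ge1}c_n\big(\sqrt n\|U_n\|_E+\|U_n\|_D\big),\qquad |q|_\flat=\sum_{n\ge1}c_n\sqrt n\|\nabla q_n\|,\\
[U]^2=\delta^{1/3}\int_0^{1/\theta}\|U-U(-h)\|_\cV^2\,h^{-5/3}dh,\qquad \|U\|_X=[U]+\|U\|_* .
\end{gather*}
The Banach space $X$ consists of the self-similar $U$ with $U_n\in\cV$ for $n\ge1$, $U=\int_{-\infty}^0\dot U\,dt$, and finite norm. The integral converges in $\|\cdot\|_D$ by \eqref{hom}. We use the same letter for the space of first components. The space $Y$ consists of the functions that scale like $\Delta q$ and $\nabla u$. Its norm is defined in the same way, with the $E$-norms omitted and the $D$-norms replaced by $L^2$-norms. Thus $\Delta:X\to Y$ is bounded. On self-similar functions, $\Delta^{-1}$ is defined by inverting the Dirichlet Laplacian on the time derivative and integrating from $t=-\infty$.

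For $f$ vanishing on $\partial K$, define functions of $z$ by
\[
e_f=w^{1/2}\|w\nabla f\|_{L^2(\omega)},\qquad d_f=w^{-1/2}\|w^2\nabla^2f\|_{L^2(\omega)},\qquad m_f=\|w\nabla f\|_{L^3(\omega)},
\]
and put $|f|_\infty=\sup_z(m_f+d_f)$. The $L^2(dz)$-norms of $e_f$ and $d_f$ are $\|\nabla f\|$ and $\|\nabla^2f\|$. On each section, $\nabla_yf$ has zero mean and $\partial_zf$ has zero trace. So the Poincar\'e and Sobolev inequalities on $\omega$ give
\begin{equation}\label{sect}
e_f\lesssim wd_f,\qquad \|f\|_{L^\infty(\omega)}\lesssim m_f\lesssim\min\big(w^{1/2}d_f,\ e^{-\theta|z|/6}(e_f+d_f)\big).
\end{equation}
Finally, let $B(f,g)=fg+\Delta^{-1}(f\Delta g+g\Delta f)$. Integration by parts gives
\begin{equation}\label{tri}
(\nabla B(f,g),\nabla\eta)=2\int_Kf\nabla g\cdot\nabla\eta+g\nabla f\cdot\nabla\eta+\eta\nabla f\cdot\nabla g .
\end{equation}

\begin{lemma}\label{prod}
For $f,g\in X$ we have
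\begin{gather}
|f|_\infty\lesssim\|f\|_X^{3/4}\|f\|_*^{1/4},\qquad \sum_{j\ge1}\sqrt j\,\gamma_j|f_j|_\infty\lesssim\|f\|_*,\label{sup}\\
\|fg\|_X+\|\Delta^{-1}(f\Delta g)\|_X\lesssim\|f\|_X\|g\|_X,\label{alg}\\
|B(f,g)|_\flat\lesssim\sum_{j\ge0}\sum_{n\ge1}\gamma_jc_n\sqrt n\,\big(\|m_{f_j}e_{g_n}\|_{L^2(dz)}+\|m_{g_j}e_{f_n}\|_{L^2(dz)}\big).\label{flat}
\end{gather}
Moreover, the mean of $w\nabla f$ over a $z$-interval of length $l\le1/(4\theta)$ is $O((\delta l)^{-1/6}\|f\|_X)$ in $L^3(\omega)$.
\end{lemma}
\begin{proof}
For $j\ge1$, \eqref{shift}, \eqref{sect} and the one-dimensional Sobolev inequality give
\[
|f_j|_\infty^2\lesssim\|f_j\|_\cV\big(\|f_{j+1}\|_\cV+\theta j\|f_j\|_\cV\big).
\]
Since $c_j/c_{j+1}=j\delta/r$, the second bound in \eqref{sup} follows.

For the first bound, regard $\mathsf f=(w\nabla f,w^{3/2}\nabla^2f)$ as a function of $z$ with values in $L^3(\omega)\times L^2(\omega)$. For $h\le1/\theta$, the time shift by $-h$ translates $z$ by $l=\theta^{-1}\log\ell(-h)$, which is comparable to $h$. Put $\varpi(l)=\|f-f(-h)\|_\cV$. By \eqref{hom}, $\theta l\|\nabla^2f\|\lesssim\varpi(l)\lesssim l\delta^{1/2}\|f\|_*$. With \eqref{sect}, this gives $\|\mathsf f-\mathsf f(\cdot-l)\|_{L^2(dz)}\lesssim\varpi(l)$. So for $l\le l_0=1/(4\theta)$, the means of $\mathsf f$ over two adjacent intervals of length $l$ differ by at most a constant times
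\[
l^{-1}\|\varpi\|_{L^2(0,2l)}\lesssim\min\big((\delta l)^{1/2}\|f\|_*,\ (\delta l)^{-1/6}[f]\big).
\]
For $l=l_0$ the means themselves obey this bound. For the second component, this follows from the bound on $\|\nabla^2f\|$. For the first, the means tend to zero as $z\to-\infty$, and the factor $e^{-\theta|z|/6}$ in \eqref{sect} lets us sum the differences over consecutive intervals. Summing over dyadic $l\le l_0$ proves the first bound in \eqref{sup} and the last assertion.

H\"older's and Sobolev's inequalities on $\omega$ give $e_{fg}\lesssim m_fe_g$ and $d_{fg}\lesssim m_fd_g+d_fm_g$. They also give $\|f\Delta g\|\lesssim\|m_fd_g\|$ and, after one integration by parts,
\[
\|f\Delta g\|_{\dot H^{-1}}\lesssim\min\big(\|m_fe_g\|,\|e_fm_g\|\big).
\]
In each of these estimates, either factor can be bounded by $|\cdot|_\infty$, leaving the other in $\cV$. Apply Leibniz' rule and put the supremum on the factor with fewer time derivatives, using $\sqrt{n+j}\,c_{n+j}\binom{n+j}{j}\lesssim\gamma_jc_n\sqrt n$ for $j\le n$. This gives \eqref{flat} and the $\|\cdot\|_*$-part of \eqref{alg}. The remaining part follows from the product rule for differences, since $|f(-h)|_\infty\le|f|_\infty$.
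\end{proof}

For a family $q$ that is bounded in $X$, we write $q\weak q_\infty$ if $\delta^{-j}q_j\to\partial_\zeta^jq_\infty$ for every $j$, locally uniformly in $\zeta$ with values in $W^{1,3}(\omega)$. By \eqref{sup} and the Arzel\`a--Ascoli theorem, every bounded family has a convergent subsequence. If the limit has the form $A(\zeta)\varphi(y)$, then $A\in\cW$. Indeed, Fatou's lemma gives $\|A^{(n)}\|\lesssim n!\,r^{-n}$ for $n\ge1$ and a finite $\dot H^{1/3}$-seminorm, and the means of $A$ over long intervals tend to zero.

We extend the reduced profile to the cone by
\[
q^0=A_*(\delta z)e^{-\theta^2z^2}\varphi(y).
\]
The function $A_*$ belongs to $\dot H^{1/3}\cap L^6$ and is holomorphic in the strip $|\Im\zeta|<r_0$. In smaller strips it is bounded, with $A_*'\in L^2$ on horizontal lines. Cauchy's estimates on the disk $|t|\le3r/\delta$ show that $\|q^0\|_*$ is bounded, even with $2r$ in place of $r$. The seminorm $[q^0]$ is bounded as well; for the term in which the difference falls on the Gaussian, use $A_*\in L^6$. Clearly $q^0\weak A_*\varphi$. The family is also \emph{tight}: as $R\to\infty$, uniformly for small $\theta$, the supremum of $\delta^{-j}m_{q^0_j}$ and the $L^2(dz)$-norm of $c_n(e_{q^0_n}+d_{q^0_n})$ over $\{|\zeta|>R\}$ tend to zero for each $j\ge0$ and $n\ge1$.

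\subsection{The linear problem}
For $\nu$ near $\nu_*$, consider
\begin{equation}\label{lin}
\partial_tq+\partial_3u_3-\eps\Delta q=\delta^2\partial_t\psi+\theta h,\qquad \partial_tu+\nabla p-e_3\partial_3\Delta q-\varrho\eps\Delta u=\theta\Div F .
\end{equation}

\begin{lemma}\label{linear}
For $\psi\in X$ and $(h,F)\in Y$, \eqref{lin} has a unique solution $U\in X$, and
\[
\|U\|_X\lesssim|\psi|_\flat+\|(h,F)\|_Y .
\]
Its derivatives in $\nu$ satisfy the same bound. The analogous statement holds for the heat equation.
\end{lemma}
\begin{proof}
For $n\ge1$, the $n$-th time derivative of the source is square integrable near $t=-\infty$ with values in $\cV^*$. Lions' theorem gives a unique solution of the differentiated system whose energy vanishes at $t=-\infty$. By uniqueness these solutions are self-similar and are the time derivatives of one another. Integrating the first one from $-\infty$ gives $U$. The coupling terms cancel in the energy identity, which by \eqref{hom} reads
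\begin{equation}\label{en}
(2n-\tfrac12)\|U_n\|_E^2+\nu\|U_n\|_D^2=\delta^{-1}(\nabla\psi_{n+1},\nabla q_n)-(h_n,\Delta q_n)-(F_n,\nabla u_n).
\end{equation}
Thus $\sqrt n\|U_n\|_E+\|U_n\|_D\lesssim\delta^{-1}n^{-1/2}\|\nabla\psi_{n+1}\|+\|(h_n,F_n)\|$. Multiply by $c_n=n\delta c_{n+1}/r$ and sum to bound $\|U\|_*$.

Next let $\mathsf e(l)=\|U-U(-l)\|_E^2$. The energy identity for $U(t)-U(t-l)$ at $t=0$ has left side $l\mathsf e'-\mathsf e/2+\nu\|U-U(-l)\|_D^2$, and its right side is that of \eqref{en} for the differences. Integrate against $l^{-5/3}$ over $(0,1/\theta)$. After an integration by parts, $\mathsf e$ has the coefficient $\frac23-\frac12>0$, and the boundary term is nonnegative. Since $\|\nabla(\psi_1-\psi_1(-l))\|\lesssim\delta^{1/2}\min(1,\delta l)|\psi|_\flat$, we obtain the bound on $[U]$. Finally, $\partial_\nu U$ solves \eqref{lin} with $\psi=0$ and $(h,F)=(\Delta q,\varrho\nabla u)$, and the higher derivatives are treated in the same way.
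\end{proof}

Let $\cR_\nu\psi$ be the first component of the solution with $h=F=0$. We record three identities for this solution. Write $u=(u',u_3)$. For $\eta$ compactly supported in $z$ with values in $H_\omega$, the field $\tilde u=w^{-2}(\theta y\eta-\bv_d\partial_z\eta,\ \eta)$ is divergence free and vanishes on $\partial K$. For $n\ge1$, the first equation in \eqref{lin}, the second equation tested with $\tilde u$, and \eqref{Td} give
\begin{gather}
q_{n+1}+w^{-1}(\partial_z-\theta y\cdot\nabla_y)u_{n,3}-\eps\Delta q_n=\delta^2\psi_{n+1},\label{Q}\\
\iint\big[w^3u_{n+1}\cdot\tilde u+\Delta q_n\,(\partial_z-2\theta-\theta y\cdot\nabla_y)\eta\big]\,dy\,dz+\varrho\eps(\nabla u_n,\nabla\tilde u)=0,\label{M}\\
\int_\omega u_n'\cdot\bv_df=-\int_\omega(\cT_df)(\partial_z-\theta y\cdot\nabla_y)u_{n,3}-d^2\int_\omega\nabla_yu_n':\nabla_y\bv_df.\label{T}
\end{gather}
In addition $\int_\omega u_{n,3}\,dy=0$, since the flux through each section vanishes.

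\begin{lemma}\label{limit}
If $|\psi|_\flat$ is bounded, every limit of $\cR_\nu\psi$ has the form $A\varphi$, and $\delta^{-n}u_{n,3}$ tends weakly to $-A^{(n)}\varphi$ for $n\ge1$. If $f\weak A_f\varphi$, then
\[
\cR_\nu B(q^0,f)\weak\kappa R_\nu(A_*A_f)\varphi .
\]
Both statements about the first component also hold for the derivative in $\nu$.
\end{lemma}
\begin{proof}
In this proof, write $(q,u)$ for $\delta^{-1}U_1$, put $g=\delta^{-2}\psi_2$, and integrate with respect to $dy\,d\zeta$. Locally in $\zeta$, the functions $q$, $u$ and their $\zeta$-derivatives are bounded in $L^2(H^2(\omega))$ and $L^2(H^1(\omega))$ respectively, and $g$ is bounded in $L^2$. Pass to weak limits $q_\infty,u_\infty,g_\infty$. The first two are square integrable on $\omega\times\R$. Take $d=\delta$ and $a\in C_c^\infty(\R)$.

Divide \eqref{Q} by $\delta$ to get $\partial_\zeta(q_\infty+u_{\infty,3})=0$. Hence $u_{\infty,3}=-q_\infty$, and $q_\infty(\cdot,\zeta)\in H_\omega$. In the same way, \eqref{M} with $\eta=a(\zeta)\eta_0(y)$ gives $(u_{\infty,3}-\Delta_yq_\infty,\eta_0)=0$ for all $\eta_0\in H_\omega$. By Lemma \ref{cross}(a), $q_\infty=A_1(\zeta)\varphi$. So the limit of $\cR_\nu\psi$ is $A\varphi$ with $A'=A_1$; the constant of integration is fixed by the last assertion of Lemma \ref{prod}.

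Now take $\eta=a(\zeta)\varphi$ in \eqref{M} and expand each term up to $o(\theta)$. Let $\mathfrak q=\int_\omega q\varphi$ and $\bar q=\int_\omega q$, and note that $\int_\omega\varphi\,y\cdot\nabla\varphi=-1$. By \eqref{shift} and \eqref{Q}, the vertical part of the inertial term is
\[
\iint wa\varphi\,(\partial_z+3\theta)u_3=-\int w^2a\,\partial_z\mathfrak q+\theta\int a\Big(-(4+\nu)A_1+\int_\omega g_\infty\varphi\Big)+o(\theta).
\]
By \eqref{T} and Lemma \ref{cross}(b), the horizontal part is $\theta(1+\alpha)\int aA_1'''+o(\theta)$. Since $w^2\Delta q=\Delta_yq+\partial_z^2q+O(\theta)$ and $\int_\omega\Phi\,(2\varphi+y\cdot\nabla\varphi)=1$, the term containing $\Delta q$ is
\[
\int w^{-2}(b_*\bar q-\mathfrak q)\,\partial_za+\theta\int a(A_1-A_1''')+o(\theta).
\]
Because $\delta\|\nabla\bv_\delta\varphi\|\to0$, the viscous term is $-\theta\varrho\nu\int aA_1+o(\theta)$. Integrating \eqref{Q} over $\omega$ shows that $\theta^{-1}\partial_z\bar q$ tends weakly to $\nu b_*|\omega|A_1+\int_\omega g_\infty$, while $\bar q\to0$. Finally, $w^2-w^{-2}=4\theta z+O(\theta^2z^2)$ gives
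\[
-\int w^2a\,\partial_z\mathfrak q-\int w^{-2}\mathfrak q\,\partial_za=-\theta\int a(4\zeta A_1'+2A_1)+o(\theta).
\]
Adding these terms, we find
\[
4\zeta A_1'+(5+\nu d_*)A_1-\alpha A_1'''=\int_\omega g_\infty\Phi .
\]
If $\psi=B(q^0,f)$, then \eqref{tri} shows that the right side equals $\kappa(A_*A_f)''$. So \eqref{red} holds with $F=\kappa A_*A_f$, up to an additive constant. Testing with $R^{-1}a(\zeta/R)$ and letting $R\to\infty$ shows that this constant is zero. The claims about $\partial_\nu$ follow by taking difference quotients, since the second derivatives in $\nu$ are uniformly bounded.
\end{proof}

The next lemma is where dispersion supplies compactness.

\begin{lemma}\label{compact}
If $|\psi|_\flat$ is bounded and $q=\cR_\nu\psi\weak0$, then $|B(q^0,q)|_\flat\to0$.
\end{lemma}
\begin{proof}
Let $\hat\chi(\zeta)$ be a cutoff with compact support, and put $f=\hat\chi q_n$. Define
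\[
\fe_n=\|U_n\|_E+n^{-1/2}\|U_n\|_D+\delta n\big(\|U_{n-1}\|_E+n^{-1/2}\|U_{n-1}\|_D\big)+\|\nabla\psi_n\| .
\]
By Lemma \ref{linear}, $\sum_{n\ge2}c_n\sqrt n\,\fe_n\lesssim|\psi|_\flat$. We claim that for $0<\gamma<1$ and $n\ge2/\gamma$,
\begin{equation}\label{loc}
\|f\|_{H^1(\omega\times\R)}\lesssim\big(\gamma+(\gamma n)^{-1}+\delta^{1/4}\big)\fe_n,
\end{equation}
with a constant that depends only on $\hat\chi$. Note that $w=1+O(\delta^2)$ on the support of $\hat\chi$.

\smallskip
\textbf{Step 1: Extreme frequencies.} By \eqref{shift}, $f=\partial_z(\hat\chi q_{n-1})$ up to an error of size $(n^{-1}+\delta^2)\fe_n$ in $H^1$. If $n\ge\delta^{-5/2}$, then \eqref{loc} follows from $\|U_{n-1}\|_D\le\delta^{-1}n^{-1/2}\fe_n$. So let $n\le\delta^{-5/2}$, and let $k$ be the frequency dual to $z$. The same identity bounds the part of $f$ with $|k|\le\gamma\delta n$ as required. The part with $|k|\ge\delta^{-3/2}$ has $H^1$-norm at most $\delta^{3/2}\|f\|_{H^2}\lesssim\delta^{1/4}\fe_n$.

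\smallskip
\textbf{Step 2: Intermediate frequencies.} Let $\eta$ take values in $H_\omega$ and have frequencies $\gamma\delta n\le|k|\le\delta^{-3/2}$. Take $d=\delta n^{-1/2}$. We have $\theta n\|U_{n-1}\|_E\le\delta^2\fe_n$ and $\theta\|U_{n-1}\|_D\le\delta^2n^{-1/2}\fe_n$. So \eqref{Q} at level $n-1$ gives, in $L^2$ on the support of $\hat\chi$,
\begin{equation}\label{kin}
u_{n,3}=-q_n+O(\delta^2\fe_n).
\end{equation}
Use \eqref{M} at level $n-1$ with $\tilde\eta=\hat\chi\eta$, and estimate its three terms.
\begin{itemize}
\item The viscous term is $O(\fe_n)(\delta^2\|\tilde\eta\|_{H^1}+\delta\|\partial_z\tilde\eta\|+\delta^2\|\partial_z^2\tilde\eta\|)$, by \eqref{Td}.
\item Since $\Delta q_n=(\partial_z+2n\theta)\Delta q_{n-1}$, the term containing $\Delta q_{n-1}$ equals
\[
\iint\nabla_{y,z}q_n\cdot\nabla_{y,z}\tilde\eta+O(\delta^2\fe_n\|\tilde\eta\|_{H^1}).
\]
\item By \eqref{T} and \eqref{kin}, the inertial term equals $-\iint(q_n\tilde\eta+\partial_zq_n\,\cT_d\partial_z\tilde\eta)$, with an error of the same size as the viscous term. Here we use $(d+\theta)\|U_n\|_D\lesssim\delta\fe_n$, and $\cT_d$ is extended by zero on constants.
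\end{itemize}
Moving $\hat\chi$ from $\eta$ to $q_n$ costs $O(\fe_n)(\delta\|\partial_z\eta\|+\delta^2\|\eta\|)$. By \eqref{kin}, the sectional mean of $f$ is $O(\delta^2\fe_n)$ in $L^2(dz)$. Subtract this mean times a fixed invariant bump function of integral one, to obtain $f^\circ$ with values in $H_\omega$. In the present range of frequencies, this changes $f$ by $O(\delta^{1/2}\fe_n)$ in $H^1$. Altogether,
\[
\Big|\int\mathfrak a_k(\hat f^\circ,\hat\eta)\,dk\Big|\lesssim\fe_n\big\|\epsilon(k)\|\hat\eta\|_k\big\|_{L^2(dk)},\qquad
\epsilon(k)=\begin{cases}\delta|k|,&|k|\le1,\\ \delta^{1/2},&|k|>1.\end{cases}
\]
Since $\epsilon(k)\le((\gamma n)^{-1}+\delta^{1/2})\min(k^2,1)$, Lemma \ref{cross}(c) completes the proof of \eqref{loc}.

\smallskip
\textbf{Step 3: Conclusion.} Apply \eqref{flat} with $f=q^0$ and $g=q$. By \eqref{sup}, the terms with $j>j_0$ sum to $O(j_0^{-1/2})$, so we may fix $j$. In the sum containing $m_{q_j}e_{q^0_n}$, the terms with large $n$ are uniformly small, because $q^0$ is bounded for the radius $2r$. Each remaining term tends to zero, by tightness and $q\weak0$. In the sum containing $m_{q^0_j}e_{q_n}$, the region $|\zeta|>R$ contributes little when $R$ is large. In $|\zeta|\le R$, the terms with large $n$ have small sum by \eqref{loc}, and each remaining term tends to zero.
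\end{proof}

\subsection{Construction of the profile}
Put $\check q=\Delta^{-1}(\rho^2\Delta q)$. Dividing the first equation in \eqref{scalar} by $\rho^2$ shows that \eqref{scalar} is equivalent to \eqref{lin} for $(\check q,u)$, with
\[
\psi=\delta^{-2}(\check q-q/\rho)=B(q,q)+O(\delta^2),\qquad h=\nu(\rho^{-2}-\rho^2)\Delta q=O(\delta^2),\qquad F=0 .
\]
By \eqref{alg} and Lemma \ref{linear}, it therefore takes the form
\begin{equation}\label{fix}
q=\cR_\nu B(q,q)+\delta^2\mathcal E(q,\nu),
\end{equation}
where $\mathcal E$ is bounded in $C^2$ on bounded subsets of $X$, uniformly in $\theta$. The velocity is then determined by $q$. Let $q^a=\cR_{\nu_*}B(q^0,q^0)$ and $\Lambda(q)=\iint q\,\varphi\,a_*\,dy\,d\zeta$.

\begin{lemma}\label{newton}
For small $\theta$, the system consisting of \eqref{fix} and $\Lambda(q-q^a)=0$ has a real solution with $\|q-q^a\|_X+|\nu-\nu_*|=o(1)$. In particular $q\neq0$. The derivative of the system with respect to $(q,\nu)$ is invertible at this solution.
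\end{lemma}
\begin{proof}
\textbf{Step 1: The residual.} Lemmas \ref{ode} and \ref{limit} give $q^a\weak A_*\varphi$. Multiply \eqref{en} for $q^a$ by $\delta^{1-2n}$. By \eqref{tri} and tightness, the right side tends to $\kappa\int(A_*^2)^{(n+1)}A_*^{(n)}$. Differentiating \eqref{red} $n$ times and multiplying by $A_*^{(n)}$ shows that this equals $(4n-1+\nu_*d_*)\|A_*^{(n)}\|^2$. This is exactly the value of the left side of \eqref{en} at the weak limit $(A_*^{(n)}\varphi,-A_*^{(n)}\varphi e_3)$. So the norms converge, and $c_n\|q^a_n-q^0_n\|_\cV\to0$ for each $n$.

Lemma \ref{linear} also holds for the radius $2r$, so the terms with large $n$ are uniformly small. Hence $\|q^a-q^0\|_*\to0$. By \eqref{sup} and \eqref{flat}, the operator $\cR_\nu B(q^a-q^0,\cdot)$ tends to zero in norm. So $(q^a,\nu_*)$ solves the system up to $o(1)$, and the derivative there is $I-\mathsf T+o(1)$, where
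\[
\mathsf T(f,\nu')=\big(2\cR_{\nu_*}B(q^0,f)+\nu'\partial_\nu\cR_{\nu_*}B(q^0,q^0),\ \nu'-\Lambda(f)\big).
\]

\textbf{Step 2: Invertibility.} Complexify all spaces. The nonzero spectrum of $\mathsf T_0$ is discrete. So there is a path from $0$ to $1$ in $\C$ along which $I-\lambda\mathsf T_0$ is invertible. We claim that $I-\lambda\mathsf T$ is bounded below along this path, uniformly for small $\theta$. If not, there is a sequence $\theta\to0$, with $\lambda$ convergent, and unit vectors $(f,\nu')$ such that $(I-\lambda\mathsf T)(f,\nu')\to0$. By Lemma \ref{limit}, along a subsequence $f\weak A\varphi$, and the limit of $(A,\nu')$ lies in the kernel of $I-\lambda\mathsf T_0$. So $f\weak0$ and $\nu'\to0$. Then $f=\cR_{\nu_*}\psi+o(1)$ in $X$, with $\psi=2\lambda B(q^0,f)$. Lemma \ref{compact} gives $|B(q^0,f)|_\flat\to0$, and hence $\|f\|_X\to0$. This contradiction proves the claim.

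By the method of continuity, $I-\mathsf T$ has a uniformly bounded inverse. The second derivatives of the system are uniformly bounded, so the contraction principle completes the proof.
\end{proof}

We can now return to the full system and the original variables.

\begin{theorem}\label{profile}
Let $\varrho>0$, let $\theta$ be small, and let $\xi\ne0$. For every sufficiently large $M$ there are $s>0$ and a solution of \eqref{abs} in $K\times(-\infty,0)$, with $\cB=0$, of the form
\[
U_*(x,t)=\big(P_*(x/\sqrt{-t}),\ (-t)^{-1/2}u_*(x/\sqrt{-t})\big).
\]
Both $P_*$ and $u_*$ are nonzero. Moreover $P_*\in L^\infty$, $Z_*=(\nabla P_*,u_*)\in L^4$, $\nabla Z_*\in L^2$, and $\partial_t^nU_*\in\cV$ for all $n\ge1$.
\end{theorem}
\begin{proof}
Fix $\theta$. In \eqref{scaled}, write $\widehat Q=\rho(N+q^\perp)$ with $q^\perp:N=0$. The equations for $(\rho,v)$ are \eqref{scalar} with additional sources $(h,F)$ that vanish when $q^\perp=0$ and $s^{-1}=0$. The remaining equation is
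\[
\partial_tq^\perp-\eps\Delta q^\perp=\eps\delta^2\rho^{-1}\big(\Delta(qq^\perp)-q\Delta q^\perp-q^\perp\Delta q\big)+O(s^{-1}).
\]
Every $U\in X$ has $\nabla Z\in L^2$ and $Z\in L^4$, as one sees by integrating $\dot U$ in time. All the additional terms are products of type $L^\infty\cdot L^2$ or $L^\infty\cdot L^4\cdot L^4$. By Leibniz' rule they are smooth maps into $Y$, with bounds that may now depend on $\theta$.

At $s^{-1}=0$, Lemma \ref{newton} gives a solution with $q^\perp=0$. The derivative with respect to $q^\perp$, $(q,\nu)$ and $u$ is triangular there. Its first diagonal block is $I+O(\delta^2)$ after inverting the heat operator, by \eqref{alg} and Lemma \ref{linear}. The second is invertible by Lemma \ref{newton}, and the third is the identity. The implicit function theorem gives a solution for all large $s$, with $\nu=\nu(s)$ continuous and tending to a positive limit. Thus $M=k_0s^2\theta\nu(s)$ takes all large values.

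Undo the scaling and move the singular time to $0$. We have $P_*\ne0$ by construction. If $u_*$ were zero, then $P_*$ would solve the heat equation, and \eqref{en} with $n=1$ would give $P_*=0$.
\end{proof}

\section{Blow-up in a bounded domain}\label{sec:bounded}
From now on all parameters are fixed, and constants may depend on them. Put $\tau=-t$ and $Q_*=Q_b+P_*$. Let $\Omega$ be a bounded convex domain with $\Omega\cap\{x_3<1\}=K_1$, so that $\Omega\subset K$. We first show that the profile decays algebraically, by Widman's hole-filling argument \cite{Wid}.

\begin{lemma}\label{tail}
There are $\gamma\in(0,\frac18)$ and a bounded function $Q_\infty$, homogeneous of degree zero, such that at $\tau=1$,
\[
\langle x\rangle^{2\gamma}(Q_*-Q_\infty,\dot Q_*)\in L^\infty,\qquad \langle x\rangle^{2\gamma}(Z_*,\dot Z_*)\in L^4,\qquad \langle x\rangle^{2\gamma}(\nabla Z_*,\nabla\dot Z_*,\dot Z_*,\ddot Z_*)\in L^2 .
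\]
\end{lemma}
\begin{proof}
The pair $V=\dot U_*$ solves the linearization of \eqref{abs}. Its principal part is $\cA(Q_*)$, and its lower-order sources are bounded by $|P_V||\nabla Z_*|+|Z_*||Z_V|$. Also $\dot Z_V=\frac12(3+x\cdot\nabla)Z_V$. Let $I(R)=\int_{K\setminus K_R}|Z_V|^2+|\nabla Z_V|^2$, and test the equation with $V-C_RV$ for large $R$.

After integrating $x\cdot\nabla$ by parts, the time derivative gives $\frac34\int(1-\chi_R)|Z_V|^2$. The pointwise cancellation behind \eqref{coer} gives $M\int(1-\chi_R)(|\Delta P_V|^2+\varrho|\nabla u_V|^2)$. This controls $\nabla^2P_V$ outside $K_{2R}$, by the $H^2$-estimate for $(1-\chi_R)P_V$. In each of these steps, the errors containing $\nabla\chi_R$ or $\mathsf b$ are $O(I(R)-I(2R))$. By Sobolev's inequality, the lower-order terms are $o(1)I(R)$ as $R\to\infty$. Hence $I(2R)\le\vartheta I(R)$ for some $\vartheta<1$ and all large $R$, so $I$ decays like a power of $R$.

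For small $\gamma$, this and Sobolev's inequality give the bounds on $\dot Q_*$, $\dot Z_*$ and $\nabla\dot Z_*$. The bound on $\ddot Z_*$ follows, after halving $\gamma$, by interpolation along rays with $\partial_t^3Z_*\in L^2$. Integration in time from $-\infty$ gives the bounds on $Z_*$ and $\nabla Z_*$. Finally $|x\cdot\nabla Q_*|=2|\dot Q_*|$, so $Q_*$ converges along rays at the stated rate.
\end{proof}

\subsection{The linearized problem}
For $0<\beta<\gamma/4$, write $\|g\|_\beta^2=\int_0^\infty g(\tau)^2\tau^{-2\beta-1}d\tau$. Let $\bF$ and $\bE(\cO)$ be the spaces of sources $f=(h,F)$ on $K$ and of pairs $V$ on $\cO$ that equal the integrals of their time derivatives from $t=-\infty$, with norms
\[
\|f\|_\bF=\big\|\tau^{5/4}\|\dot f\|\big\|_\beta,\qquad \|V\|_\bE=\big\|\tau^{5/4}\|\dot V\|_D+\tau^{3/4}\|\dot V\|_E\big\|_\beta .
\]
For $V=(P,u)$, put
\[
\fn(V)=\tau^{1/4}\|\nabla Z\|+\tau^{1/8}\|Z\|_{L^4}+\tau^{\gamma/2}\big\||x|^{-\gamma}P\big\|_{L^\infty}.
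\]
By the Gagliardo--Nirenberg and Morrey inequalities, each term is at most a constant times $(\tau^{-1/4}\|V\|_E)^{1-\vartheta}(\tau^{1/4}\|V\|_D)^\vartheta$ for some $\vartheta\in[\frac12,1]$. The powers of $\tau$ in $\fn$ exceed $\beta$, so Hardy's inequality gives
\begin{equation}\label{hardy}
\|\fn(V)+\fn(\tau\dot V)\|_\beta+\sup_\tau\tau^{-\beta}\fn(V)\lesssim\|V\|_\bE .
\end{equation}

On $K$ we linearize about $U_*$ and freeze the coefficient at $Q^K=Q_\infty$. On $\Omega$ we linearize about $U_a=C_{1/4}U_*$, write $Q_a=Q_b+P_a$, and freeze the coefficient at $Q^\Omega=Q_b+\chi_{1/4}(Q_\infty-Q_b)$. In both cases the left side of \eqref{abs} has the linearization
\[
\dot V+\cA(Q^\cO)V+J\cK_\cO V .
\]
The term $\cK_KV$ is a sum of products of the types $(Q_*-Q_\infty)\nabla Z$, $P\nabla Z_*$ and $Z_*Z$, with coefficients polynomial in $Q_*$ and $Q_\infty$. The operator $\cK_\Omega$ has the same structure and agrees with $\cK_K$ in $K_{1/4}$. By Lemma \ref{tail}, for $R\ge0$, and for $\tau\le1$ if $\cO=\Omega$,
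\begin{equation}\label{K}
\tau^{1/4}\big\|(\cK_\cO V,\ \tau\partial_t\cK_\cO V)\big\|_{L^2(x_3>R\sqrt\tau)}\lesssim(1+R)^{-\gamma}\big(\fn(V)+\fn(\tau\dot V)\big).
\end{equation}

Let $V=G_\cO f$ solve $\dot V+\cA(Q^\cO)V=Jf$. The coefficient does not depend on time. So we can differentiate the equation and use \eqref{coer} to get, for any $a\ge0$,
\begin{equation}\label{G}
\int_0^\infty\tau^a\|\dot V\|_D^2+a\tau^{a-1}\|\dot V\|_E^2\,d\tau\lesssim\int_0^\infty\tau^a\|\dot f\|^2d\tau .
\end{equation}
Thus $G_\cO:\bF\to\bE(\cO)$ is bounded. The same estimate allows an additional source $e$ with values in the energy space, at the cost $\|\tau^{7/4}\|\dot e\|_E\|_\beta$.

The next lemma uses the Mellin transform as in Kondrat'ev's theory \cite{Kon}.

\begin{lemma}\label{mellin}
For all but finitely many $\beta\in(0,\gamma/4)$, the operator $I+\cK_KG_K$ is invertible on $\bF$.
\end{lemma}
\begin{proof}
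Let $0\le\Re\lambda\le\gamma/4$ and $\dot f=\tau^{\lambda-2}g(x/\sqrt\tau)$ with $g\in L^2(K)$. As in Lemma \ref{linear}, there is a homogeneous solution $V$ of the frozen equation, and at $\tau=1$,
\begin{equation}\label{enl}
(\tfrac34-\Re\lambda)\|\dot V\|_E^2+M\|\dot V\|_D^2=\Re\langle Jg,\dot V\rangle,\qquad \fn(V)\lesssim\|\dot V\|_\cV .
\end{equation}
Put $T(\lambda)g=\partial_t\cK_KV|_{\tau=1}$. This family of operators on $L^2(K)$ is holomorphic near the strip and uniformly bounded on it. By Plancherel's theorem in $\log\tau$, it suffices to bound $(I+T(\lambda))^{-1}$ uniformly on the line $\Re\lambda=\beta$.

We use the following property. Let $\vartheta\in[0,1]$, let $\lambda_j$ lie in the strip, and let $g_j$ be bounded. If $(I+\vartheta T(\lambda_j))g_j\to0$ and $\dot V_j\weak0$ in $\cV$, then $g_j\to0$.

To prove it, note that by Rellich's theorem $Z_{\dot V_j}\to0$ in $L^4(K_R)$ and $\dot P_j\to0$ in $L^\infty(K_R)$ for every $R$. Integrating in time, the same holds for $V_j$, by dominated convergence. With Lemma \ref{tail}, it follows that the terms in $\cK_KV_j$ and $\partial_t\cK_KV_j$ that contain neither $\nabla Z_{V_j}$ nor $\nabla Z_{\dot V_j}$ tend to zero in $L^2$. Therefore $\dot V_j+\cA_\vartheta V_j\to0$ in $\cV^*$, where $\cA_\vartheta=(1-\vartheta)\cA(Q_\infty)+\vartheta\cA(Q_*)$ again satisfies \eqref{coer}. Testing with $C_RV_j$ gives $\nabla Z_{V_j}\to0$ in $L^2(K_R)$, so $\dot Q_*\nabla Z_{V_j}\to0$ in $L^2(K)$. The differentiated equation now gives $\ddot V_j+\cA_\vartheta\dot V_j\to0$ in $\cV^*$. Its energy identity, which has the same left side as \eqref{enl}, gives $\dot V_j\to0$ in $\cV$. Hence $T(\lambda_j)g_j\to0$ and $g_j\to0$.

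For fixed $\lambda$, $g_j\weak0$ implies $\dot V_j\weak0$. So $I+\vartheta T(\lambda)$ has closed range and finite-dimensional kernel for every $\vartheta$, and by homotopy $I+T(\lambda)$ is Fredholm of index zero. If instead $|\Im\lambda_j|\to\infty$, the differentiated equation shows that $\lambda_j\dot V_j$ is bounded against each compactly supported test pair. So again $\dot V_j\weak0$. Thus $I+T(\lambda)$ has a uniformly bounded inverse for large $|\Im\lambda|$. By the analytic Fredholm theorem, it is invertible at all but finitely many points of the strip.
\end{proof}

Fix such a $\beta$. For small $t_0>0$, let $\chi^0=\chi(\tau/t_0)$. Functions on $\Omega$ are extended by zero to $K$.

\begin{lemma}\label{transfer}
The norm of $\chi^0(\cK_\Omega G_\Omega-\cK_KG_K)$ on $\bF$ tends to zero as $t_0\to0$.
\end{lemma}
\begin{proof}
Let $V=G_\Omega f-G_Kf$. In $K_{1/4}$, $\dot V$ solves the homogeneous frozen equation. Suppose first that $\dot f$ is square integrable in space and time. Extend it by zero to $t>0$, continue both solutions, and let $\hat V$ be the Fourier transform of $\dot V$ at a time frequency $k$. Put
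\[
I(R)=\int_{K_R}|k||Z_{\hat V}|^2+|\nabla Z_{\hat V}|^2 .
\]
The real and imaginary parts of the two energy identities bound $I(1/4)$ by the squared norm of the transformed source, uniformly in $k$. For $R\le1/8$, test the homogeneous equation with $C_R\hat V$, and again take real and imaginary parts. All errors are supported in the shell, so $I(R)\lesssim I(2R)-I(R)$. Hence $I(R)\lesssim R^{2\kappa_1}I(1/4)$ for some $\kappa_1>0$.

By Plancherel's theorem, the map $\dot f\mapsto\nabla Z_{\dot V}|_{K_R}$ has norm $O(R^{\kappa_1})$ on $L^2(d\tau)$. By \eqref{G}, it is bounded on $L^2(\tau^2d\tau)$. By the Stein--Weiss interpolation theorem \cite{SW}, its norm on $L^2(\tau^{3/2-2\beta}d\tau)$ is $O(R^{\kappa_2})$ for some $\kappa_2>0$. The inequalities that lead to \eqref{hardy} hold on $K_R$ uniformly in $R$, with $\vartheta\ge\frac12$. So the part of the operator in $K_R$ has norm $O(R^{\kappa_2/2})$. By \eqref{K}, the part outside $K_R$ has norm $O((\sqrt{t_0}/R)^\gamma)$. Let $t_0\to0$ and then $R\to0$.
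\end{proof}

\subsection{The singular solution}
We can now prove the main result, which we state for general $L$.

\begin{theorem}\label{main}
Let $\varrho>0$, and let $\omega$ be a disk or a regular polygon with sufficiently many sides, centered at $0$. For every sufficiently small $\theta>0$ and every $\xi\ne0$ there is $\mu_0$ with the following property. Let $L>0$, $\mu\ge\mu_0\sqrt L$ and $M=\mu/(\varrho L)$. Then there is $s>0$ such that, for all $a,b\in\R$ and $c>0$, and for every bounded convex domain $\Omega$ with $\Omega\cap\{x_3<1\}=K_1$, the problem \eqref{BE}--\eqref{BC} has a strong solution on a finite interval $[0,T)$ for which
\[
\lim_{t\to T}(T-t)^{1/4}\|\nabla u(t)\|_{L^2(\Omega)}\in(0,\infty),\qquad \lim_{t\to T}(T-t)^{1/4}\|\nabla^2Q(t)\|_{L^2(\Omega)}\in(0,\infty).
\]
The rescaled tensors $Q(\sqrt{T-t}\,x,t)$ converge, uniformly on bounded subsets of $K$, to a nonconstant function. Every weak solution with the same initial value coincides with this solution on $[0,T)$. In particular, the conclusion holds in the pyramid $\Omega=K_1$.
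\end{theorem}
\begin{proof}
We return to $L=1$ and take $U_*$ from Theorem \ref{profile}. We look for a solution $U=U_a+V$ for $0<\tau<t_0$.

\smallskip
\textbf{Step 1: The cutoff error.} The functional $\mathsf E=\dot U_a+\cA(Q_a)U_a+J\cC(U_a,U_a)$ vanishes on test pairs supported in $K_{1/4}$. So $\langle\mathsf E,\tilde U\rangle=\langle\mathsf E,\tilde U-C_{1/8}\tilde U\rangle$, which involves $U_a$ only where $x_3>1/8$. By Lemma \ref{tail}, we can write $\mathsf E=e+Jf_0$, where $e$ comes from the time derivative and, for $\tau\le1$,
\[
\|e\|_E+\tau\|\dot e\|_E\lesssim\tau^{\gamma-3/4},\qquad \|f_0\|+\tau\|\dot f_0\|\lesssim\tau^{\gamma-1/4}.
\]
So the solution of $\dot V_0+\cA(Q^\Omega)V_0=-\chi^0\mathsf E$ satisfies $\|V_0\|_\bE\lesssim t_0^{\gamma-\beta}$.

\smallskip
\textbf{Step 2: The nonlinear terms.} Equation \eqref{abs} for $U_a+V$ reads
\[
\dot V+\cA(Q^\Omega)V+J\cK_\Omega V+J\mathcal N(V)+\mathsf E=0 .
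\]
Here $\mathcal N(V)$ consists of $-\cB(Q_a+P)$ and of products of the types $P\nabla Z$, $P^2\nabla Z_a$ and $ZZ$, with coefficients polynomial in $Q_a$ and $P$. Agmon's inequality gives $\big\|\|\tau\dot P\|_{L^\infty}\big\|_\beta\lesssim\|V\|_\bE$. Integrating in time, and using $\|\dot P\|_{L^\infty(\Omega)}\lesssim\|\dot V\|_D$ for $\tau\ge1$, we also get $\sup_\tau\|P\|_{L^\infty}\lesssim\|V\|_\bE$.

Differentiate the products once in time. In each resulting term, estimate one factor containing $V$ in $\|\cdot\|_\beta$, choosing the differentiated one if there is such a factor. Bound the other factors uniformly in time, by \eqref{hardy}, Lemma \ref{tail} and the bound on $P$. The bulk terms contain no spatial derivatives and gain the factor $t_0^{1/4-\beta}$. For $V,V'$ in the unit ball of $\bE(\Omega)$, we obtain
\begin{gather*}
\|\chi^0\mathcal N(0)\|_\bF\lesssim t_0^{1/4-\beta},\\
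\|\chi^0(\mathcal N(V)-\mathcal N(V'))\|_\bF\lesssim\big(t_0^{1/4-\beta}+\|V\|_\bE+\|V'\|_\bE\big)\|V-V'\|_\bE .
\end{gather*}

\textbf{Step 3: The fixed point.} By Lemmas \ref{mellin} and \ref{transfer}, the operator
\[
\mathcal P=I+\cK_KG_K+\chi^0(\cK_\Omega G_\Omega-\cK_KG_K)
\]
has a uniformly bounded inverse on $\bF$ for small $t_0$. The contraction principle gives a small solution $f$ of
\[
\mathcal Pf=-\chi^0\big(\cK_\Omega V_0+\mathcal N(V_0+G_\Omega f)\big).
\]
Let $V=V_0+G_\Omega f$. For $\tau<t_0$ we have $\chi^0=1$, so $f=-\cK_\Omega V-\mathcal N(V)$ and $U=U_a+V$ solves \eqref{abs}. It lies in $H^1_{\rm loc}([-t_0,0);\cV)$. After a shift of time, it is a strong solution with $T=t_0$.

By \eqref{hardy}, $\fn(V)\lesssim\tau^\beta$. By Lemma \ref{tail}, $\tau^{1/4}\|\nabla Z_a-\nabla Z_*\|_{L^2(K)}\lesssim\tau^\gamma$. So the two limits in the statement are $\|\nabla u_*\|$ and $\|\nabla^2P_*\|$, which are nonzero, and the rescaled tensors converge to $Q_b+P_*$. The assertion about weak solutions is Lemma \ref{ws}.
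\end{proof}

\begin{remark}
The constant $s$ does not depend on $a,b,c$. If $c>0$, $0<b<2cs$ and $a=(bs-2cs^2)/3$, then $Q_b$ is a global minimizer of $\cF_B$. The boundary data are then those of an undistorted nematic at rest, and the singularity is produced by the initial data alone.
\end{remark}

\begin{remark}
For these data, no weak solution belongs to $L^\infty(0,T;H^1\times H^2)$, and $Q$ is not uniformly continuous on $\Omega\times[0,T)$. Hence a convergence theory for discretizations of \eqref{BE} that covers all strong data on convex polyhedra cannot assume strong solutions on arbitrary time intervals. Results in the energy class, such as that of \cite{BW}, are needed.
\end{remark}

\appendix
\section{The reduced equation}\label{app:ode}
We prove Lemma \ref{ode}. Put $g=(1+\nu d_*)/4$. For a parameter $\eta>0$, let $l^3=\alpha\eta/4$ and substitute $\zeta=l(x+1/\eta)$ and $A=4lB/(\kappa\eta)$. In this appendix $B$ denotes the new unknown. The equation $A=\kappa R_\nu(A^2)$ becomes $B=\mathsf R_\eta(B^2)$, where $B=\mathsf R_\eta F$ solves
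\[
(1+\eta x)B'+\eta gB-B'''=F' .
\]
With $\Theta(k)=k+k^3/3$, the solution is given by
\begin{equation}\label{Rform}
\hat B(k)=\frac i\eta\int_k^{\pm\infty}(p/k)^{1-g}e^{i(\Theta(k)-\Theta(p))/\eta}\hat F(p)\,dp\qquad(\pm k>0).
\end{equation}
For fixed $\eta$, Fubini's theorem shows that $\mathsf R_\eta$ is bounded on $\cW_r$ and holomorphic in $g$ for $\Re g>0$. The homogeneous solutions $|k|^{g-1}e^{i\Theta/\eta}1_{\pm k>0}$ are not in $\hat\cW_r$, so the solution is unique.

Let $\cZ$ be the space of functions $B$ for which $\hat B$ is holomorphic on the double sector $|\Im k|<|\Re k|/3$ and
\[
\|B\|_\cZ=\sup|k|^{3/4}(1+|k|)^2e^{|\Re k|}|\hat B(k)|<\infty .
\]
Computing convolutions along lines through the origin shows that $\cZ$ is an algebra. Let $|g-\frac12|\le\frac18$. In \eqref{Rform}, deform the path so that it runs vertically down from $k$ to the lower edge of the sector, and then outward along this edge. If $t$ is arclength, then on this path
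\[
|\Re p|\ge|\Re k|,\qquad |p|\gtrsim|k|+t,\qquad \Im(\Theta(p)-\Theta(k))\le-c_0t
\]
for some $c_0>0$. Hence $\mathsf R_\eta$ is bounded on $\cZ$ uniformly in $\eta$. Let $\mathsf R_0=(1-\partial_x^2)^{-1}$. An integration by parts gives
\[
\widehat{(\mathsf R_\eta-\mathsf R_0)F}(k)=\int k^{g-1}e^{i(\Theta(k)-\Theta(p))/\eta}\big(p^{1-g}\hat F/\Theta'\big)'dp .
\]
Since $\int_0^\infty t^{-1/4}e^{-c_0t/\eta}dt\lesssim\eta^{3/4}$, we get
\begin{equation}\label{R0}
\|(\mathsf R_\eta-\mathsf R_0)F\|_\cZ\lesssim\eta^{3/4}\sup(1+|k|)^2e^{|\Re k|}\big(|\hat F|+|\hat F'|\big).
\end{equation}

The soliton $B_0=\frac32\operatorname{sech}^2(x/2)$ satisfies $B_0=\mathsf R_0(B_0^2)$ and $\hat B_0=6\pi k/\sinh\pi k$. The supremum in \eqref{R0} is finite for $F=B_0'$, and it is $\lesssim\|v\|_\cZ$ for $F=B_0v$. In particular, $v\mapsto\mathsf R_0(B_0v)$ is compact on $\cZ$, by the Arzel\`a--Ascoli theorem. We solve
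\begin{equation}\label{LS}
B=\mathsf R_\eta(B^2+\lambda B_0'),\qquad (B,B_0')=0
\end{equation}
for $B=B_0+v$ and $\lambda\in\C$. At $\eta=0$, the linearization is Fredholm of index zero. An element of its kernel is bounded and satisfies $-v''+v-2B_0v=\lambda B_0'$. Pairing with $B_0'$ gives $\lambda=0$. Then $v$ is a multiple of $B_0'$, and so $v=0$. By \eqref{R0} and the contraction principle, \eqref{LS} has for small $\eta$ a solution with $\|v\|_\cZ+|\lambda|\lesssim\eta^{3/4}$. It is holomorphic in $g$, and the derivative of \eqref{LS} in $(B,\lambda)$ is invertible there.

Pair the differential form of \eqref{LS} with $B_0$. The terms linear in $v$ and independent of $\eta$ cancel, and we find
\[
-\lambda\|B_0'\|^2=(v^2,B_0')+\eta(xB'+gB,B_0)=\eta(g-\tfrac12)\|B_0\|^2+O(\eta^{3/2}).
\]
Fix a small $\eta$. By Rouch\'e's theorem, $\lambda$ has exactly one zero $g_*$ in the disk $|g-\frac12|<\frac18$, and it is simple. By symmetry, $g_*$ and the corresponding $B_*$ are real. This gives $\nu_*=(4g_*-1)/d_*>0$ and $A_*$, with $r_0=l$. We let $a_*$ be $B_0'$ in the variable $\zeta$. Since $\partial_g\lambda\neq0$, the map $(B,g)\mapsto(B-\mathsf R_\eta(B^2),(B,B_0'))$ has an invertible derivative on $\cZ\times\C$ at $(B_*,g_*)$.

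It remains to pass from $\cZ$ to $\cW_r$, where $r<1$ in the variable $x$. The space $\cZ$ is dense in $\cW_r$, since it contains the functions with Fourier transform $k^je^{-2|k|}1_{\pm k>0}$. So $I-\mathsf T_0$ has dense range. Next, $F\mapsto B_*\mathsf R_\eta F$ is compact on $\cW_r$. Indeed, when $\hat F$ is $e^{-r|p|}$ times the Dirac mass at $p$, the image depends continuously on $p$ and tends to zero as $p\to0$. It also tends to zero as $|p|\to\infty$, by the Riemann--Lebesgue lemma. For in that case \eqref{Rform} is concentrated, in the weighted norm, within a bounded distance of $p$, where it oscillates at a rate of order $p^2$, and it is then convolved with $\hat B_*$. These images therefore form a precompact set, and so does their absolutely convex hull. Thus $\mathsf T_0^2$ is compact and $I-\mathsf T_0$ is Fredholm of index zero. Having dense range, it is invertible. \qed

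\section{Weak--strong uniqueness}\label{app:ws}
We prove Lemma \ref{ws} by the relative energy method; compare \cite{YZ}. Let $U$ be weak, let $\bar U$ be strong, and put $V=U-\bar U$. By interpolation, $P\in L^4_tL^\infty_x\cap L^6_tL^{18}_x$. Hence $\dot U\in L^1_t\cV^*$, $\dot Q\in L^2_tL^{6/5}_x$ and $\cF_B'(Q)\in L^2_tL^6_x$. So the chain rule holds for $\int\cF_B(Q)$. Subtracting it from the energy inequality gives
\[
\tfrac12\|U(t)\|_E^2+M\int_0^t\|U\|_D^2\le\tfrac12\|U(0)\|_E^2+\int_0^t\langle J\cB(Q),U\rangle .
\]
The regularity of $\bar U$ allows us to differentiate the energy inner product of $U$ and $\bar U$. Using \eqref{coer}, we obtain for almost every $t$
\[
\tfrac12\|V(t)\|_E^2+M\int_0^t\|V\|_D^2\le\int_0^t\big\langle(\cA(\bar Q)-\cA(Q))\bar U+J\big(\cB(Q)-\cB(\bar Q)-\cC(V,\bar U)-\cC(\bar U,V)\big),V\big\rangle .
\]
On compact time intervals, $\|\bar U\|_\cV$ and $\|V\|_E$ are bounded, and $\cB$ has degree five. So by Agmon's inequality the integrand is at most a constant times
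\[
\big(\|P_V\|_{L^\infty}+\|P_V\|_{L^\infty}^2+\|Z_V\|_{L^3}\big)\|V\|_D\lesssim\|V\|_E^{1/2}\|V\|_D^{3/2}+\|V\|_E\|V\|_D^2 .
\]
The resulting bound on $\|V(t)\|_E^2$ is continuous in $t$. So if $V=0$ up to some time, then $\|V\|_E$ is small for a short time afterwards, and the last term can be absorbed there. Young's and Gr\"onwall's inequalities then give $V=0$ on this longer interval, and hence throughout. \qed

\end{document}
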